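# Transcendental Morse inequalities on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectured inequality $\operatorname{vol}(\alpha-\beta)\ge\alpha^n-n\alpha^{n-1}\cdot\beta$ for nef classes on every compact Kähler manifold. We also prove its stronger integral form, $\operatorname{vol}\{\theta\}\ge\int_{X(\theta,\le1)}\theta^n$, for arbitrary transcendental classes on projective manifolds, on Kähler manifolds of nonnegative Kodaira dimension, and on all Kähler threefolds.

## 1. Introduction

Throughout, $X$ is a connected compact Kähler manifold of dimension $n\ge2$, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Following Boucksom [Bo], the volume of $\alpha\in H^{1,1}(X,\mathbb R)$ is
$$\operatorname{vol}(\alpha)=\sup\Big\{\int_XT_{ac}^n:\ T\in\alpha\text{ a closed positive current}\Big\},$$
and is $0$ if there is no such current. It is positive exactly when $\alpha$ is big, that is, contains a Kähler current.

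Let $\theta$ be a real $(1,1)$-form on a complex manifold $U$ of dimension $d$. Write $U(\theta,q)$ for the set where $\theta$ is nondegenerate with exactly $q$ negative eigenvalues, and put
$$P_U(\theta)=\int_{U(\theta,0)}\theta^d,\qquad M_U(\theta)=\int_{U(\theta,0)\cup U(\theta,1)}\theta^d .$$
Both integrands, extended by zero, depend continuously on the value of $\theta$ at a point.

Demailly's **transcendental Morse conjecture** [BDPP, Conjecture 10.1] has two parts.

* **(I)** $\operatorname{vol}\{\theta\}\ge M_X(\theta)$ for every smooth closed real $(1,1)$-form $\theta$.
* **(II)** $\operatorname{vol}(\alpha-\beta)\ge\alpha^n-n\alpha^{n-1}\cdot\beta$ for all nef classes $\alpha,\beta$.

Part (I) implies part (II).

### Previous results

* Demailly [D1] proved (I) for classes of line bundles. The paper [BDPP] treats certain deformation limits of that case.
* Building on work of Chiose and Xiao, Popovici [Po] proved that $\alpha^n>n\alpha^{n-1}\cdot\beta$ implies that $\alpha-\beta$ is big. This does not give the sharp volume bound.
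* Witt Nyström [WN] proved (II) for projective $X$.
* Demailly [D2] proved the formula of Theorem C below for line bundles on projective manifolds, and raised the transcendental question.

### New results

**Theorem A.** *Inequality (I) holds, with no rationality assumption on $\{\theta\}$, in each of the following cases:*

* (a) *$X$ is projective;*
* (b) *$X$ has Kodaira dimension $\kappa(X)\ge0$;*
* (c) *$n\le3$;*
* (d) *a Kähler model of the base of the maximal rationally connected (MRC) fibration of $X$ satisfies (a), (b) or (c);*
* (e) *$X$ is arbitrary, and $\theta$ has at most one negative eigenvalue at every point.*

**Theorem B.** *Inequality (II) holds on every compact Kähler manifold.*

**Theorem C.** *For every compact Kähler manifold $X$ and every $\alpha\in H^{1,1}(X,\mathbb R)$,*
$$\operatorname{vol}(\alpha)=\inf\{P_X(\theta):\theta\in\alpha\text{ smooth}\}.$$

By known implications ([BDPP, §10], [BFJ], and [WN] with Boucksom's appendix), Theorem B has two consequences on every compact Kähler manifold. The pseudoeffective cone is dual to the movable cone, and the volume is $C^1$ on the big cone with differential $n\langle\alpha^{n-1}\rangle$.

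**Scope.** I do not prove (I) on every Kähler manifold, and I do not treat non-Kähler manifolds. The MRC base is not uniruled. So case (d) covers all compact Kähler manifolds if one grants the standard conjecture that the non-uniruled ones have $\kappa\ge0$.

The account of earlier work is from memory, and I could not check recent preprints. Theorems B and C have short proofs and may have been found independently. Theorem A goes beyond them: to my knowledge (I) was open even on projective manifolds, where (II) has been known since [WN].

### Method

Fu [Fu] proves the minimal slope conjecture in three steps. He chooses a representative by solving an auxiliary equation, forms a plurisubharmonic envelope beneath it, and integrates a pointwise inequality that holds on the contact set. Envelopes were also central in [WN].

Sections 2 and 3 follow Fu's scheme, with the $J$-equation replaced by the linear equation $\theta\wedge g^{n-1}=c\,g^n$ for an arbitrary Gauduchon metric $g$. A quantitative form of Lamari's duality [La] then produces currents of the required mass. This proves Theorems B, C and A(e).

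For A(a)–(d) we replace the envelope by a spectral counterpart. As in [Fu], we introduce a logarithmic pole along a divisor. Its role here is to remove the locus where $\theta$ cannot be approximated by curvature forms of line bundles.

## 2. Proof of Theorem C

Let $v=\inf_{\theta\in\alpha}P_X(\theta)$.

The inequality $\operatorname{vol}(\alpha)\le v$ is known. If $\alpha$ is big and $V_\theta$ is the largest nonpositive $\theta$-psh function, then $\operatorname{vol}(\alpha)=\int_{\{V_\theta=0\}}\theta^n$, and $\theta\ge0$ on this set (Berman–Demailly; see [DT]).

We prove $\operatorname{vol}(\alpha)\ge v$, and may assume $v>0$. Fix a smooth $\theta\in\alpha$, a Kähler form $\omega$, and a smooth positive volume form $\mu$ with $\int_X\mu=v$.

Let $\mathcal E$ be the Fréchet space of smooth real $(n-1,n-1)$-forms. Let $\mathcal Z\subset\mathcal E$ be the kernel of $dd^c$, and let $\mathcal P\subset\mathcal E$ be the open cone of strictly positive forms. By linear algebra, each $\Omega\in\mathcal P$ equals $g^{n-1}$ for a unique Hermitian form $g>0$. Define
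$$\Phi(\Omega)=\int_X\Big(\frac{\mu}{g^n}\Big)^{1/n}g^n .$$
This function is positive and continuous. The arithmetic–geometric mean inequality gives
$$\Phi(\Omega)=\min\Big\{\int_X\gamma\wedge\Omega:\ \gamma\text{ a smooth positive }(1,1)\text{-form},\ \gamma^n=\mu\Big\},$$
so $\Phi$ is concave.

**Step 1. If $\Omega=g^{n-1}\in\mathcal P\cap\mathcal Z$, then $\Phi(\Omega)\le\int_X\theta\wedge\Omega$.**

The elliptic operator $f\mapsto dd^cf\wedge g^{n-1}/g^n$ has index zero. By the maximum principle its kernel consists of the constants. Since $dd^cg^{n-1}=0$, its image is therefore the space of functions with mean zero against $g^n$. So there is a smooth $\theta'\in\alpha$ with
$$\theta'\wedge g^{n-1}=c\,g^n,\qquad c=\frac{\int_X\theta\wedge\Omega}{\int_Xg^n}.$$
(This equation is used for a related qualitative purpose in [Ya].)

Since $P_X(\theta')\ge v>0$, the form $\theta'$ is positive somewhere, so $c>0$. Wherever $\theta'>0$, the arithmetic–geometric mean inequality gives $\theta'^n\le c^ng^n$. Hence $v\le c^n\int_Xg^n$. By Hölder's inequality,
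$$\Phi(\Omega)\le v^{1/n}\Big(\int_Xg^n\Big)^{1-1/n}\le c\int_Xg^n=\int_X\theta\wedge\Omega .$$

**Step 2. There is a closed positive current $T\in\alpha$ with $T(\Omega)\ge\Phi(\Omega)$ for all $\Omega\in\mathcal P$.**

By Step 1, the open convex set
$$\mathcal U=\{(\Omega,t)\in\mathcal P\times\mathbb R:\ t<\Phi(\Omega)\}$$
is disjoint from the linear subspace $\Gamma=\{(\Omega,\int_X\theta\wedge\Omega):\Omega\in\mathcal Z\}$. By Hahn–Banach, some continuous functional $(\Omega,t)\mapsto T(\Omega)-c_0t$ vanishes on $\Gamma$ and is strictly positive on $\mathcal U$.

Letting $t\to-\infty$ shows that $c_0\ge0$. If $c_0=0$, then $T(\omega^{n-1})$ would be both positive and zero. So we may normalize $c_0=1$. Then $T\ge\Phi$ on $\mathcal P$, and $T$ is a positive $(1,1)$-current.

The current $T-\theta$ annihilates $\mathcal Z$. The $(n-1,n-1)$-component of any closed real $(2n-2)$-form lies in $\mathcal Z$. Thus $T-\theta$ annihilates all closed forms, and so it is exact.

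**Step 3. $T_{ac}^n\ge\mu$ almost everywhere.**

Apply Step 2 to $\chi g^{n-1}$ for all smooth functions $\chi>0$. This gives, for every Hermitian form $g>0$, the inequality of measures
$$T\wedge g^{n-1}\ge(\mu/g^n)^{1/n}g^n.$$
Take absolutely continuous parts and let $g$ run through a countable uniformly dense set. At almost every point $x$, the inequality then holds for $T_{ac}(x)$ and every positive form $g$ on $T_xX$.

Choose $g=T_{ac}(x)+\varepsilon\omega$. The left side is at most $g^n$, so $\mu\le(T_{ac}+\varepsilon\omega)^n$ at $x$. Let $\varepsilon\to0$.

It follows that $\operatorname{vol}(\alpha)\ge\int_X\mu=v$. ∎

By Theorem C, inequality (I) for $\theta$ is equivalent to
$$M_X(\theta)\le P_X(\theta+dd^cf)\qquad\text{for all }f\in C^\infty(X,\mathbb R).\tag{$*$}$$

## 3. The contact-set argument

We use the following theorem of Chu and Zhou [CZ], also proved by Tosatti [To] in the Kähler case. *If $a>0$ is a Hermitian form on a compact complex manifold and $f$ is smooth, then*
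$$u=\sup\{w:\ w\text{ is }a\text{-psh},\ w\le f\}$$
*is an $a$-psh function of class $C^{1,1}$.*

**Lemma 1.** *Let $a>0$ and $b\ge0$ be smooth $(1,1)$-forms on $X$, not necessarily closed. Let $f,u$ be as above, and put $A=a+dd^cu$. Then*
$$\int_X\big(A^n-nA^{n-1}\wedge b\big)\le P_X(a-b+dd^cf).$$

*Proof.* At almost every point $x$, the function $u$ has a second-order Taylor polynomial $q$, and $A(x)=(a+dd^cq)(x)\ge0$. Consider such a point at which the integrand is positive. Then $A(x)>0$.

We claim that $u(x)=f(x)$. Suppose not, and take coordinates $z$ centered at $x$. Fix $\varepsilon>0$ such that $q-\varepsilon|z|^2$ is $a$-psh near $x$. For small $r$, the function
$$w=q-\varepsilon|z|^2+\varepsilon r^2/2$$
satisfies $w<f$ on $\{|z|\le r\}$, $w<u$ on $\{|z|=r\}$, and $w(x)>u(x)$. Replacing $u$ by $\max(u,w)$ on this ball contradicts the maximality of $u$.

So $f-u$ has a minimum at $x$, and $dd^cu\le dd^cf$ there. Let $t_j\ge0$ be the eigenvalues of $b$ with respect to $A$ at $x$. Positivity of the integrand means that $\sum t_j<1$. Hence $0<A-b\le a-b+dd^cf$ at $x$, and
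$$A^n-nA^{n-1}\wedge b=\Big(1-\sum t_j\Big)A^n\le\prod(1-t_j)\,A^n=(A-b)^n\le(a-b+dd^cf)^n .$$
Integrating over the set of such points proves the lemma. ∎

Below we apply Stokes' formula to $u\in C^{1,1}$. This is justified by smooth approximation in $W^{2,n}$.

**Proof of Theorem B.** Adding the same small Kähler class to $\alpha$ and $\beta$ leaves $\alpha-\beta$ unchanged. So we may assume that they contain Kähler forms $a$ and $b$. The left side of Lemma 1 then equals $\alpha^n-n\alpha^{n-1}\cdot\beta$ for every $f$. Take the infimum over $f$ and apply Theorem C. ∎

**Proof of Theorem A(e).** In this case $M_X(\theta)=\int_X\theta^n$. Fix a Kähler form $\omega$, and let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\theta_\varepsilon=\theta+\varepsilon\omega$ with respect to $\omega$. Then $\lambda_2\ge\varepsilon$.

On the open set $\{\lambda_1<\varepsilon\}$ the first eigenvalue is simple, so the orthogonal projection $\Pi$ onto its eigenline is smooth. Choose a smooth $\chi\ge0$ supported in this set and equal to $1$ on $\{\lambda_1\le0\}$. Put $b=C\chi\,\omega(\Pi\cdot,\Pi\cdot)$, with $C$ so large that $a=\theta_\varepsilon+b>0$.

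Since $b\wedge b=0$,
$$A^n-nA^{n-1}\wedge b=(A-b)^n=(\theta_\varepsilon+dd^cu)^n.$$
Lemma 1 gives $\int_X\theta_\varepsilon^n\le P_X(\theta_\varepsilon+dd^cf)$. Letting $\varepsilon\to0$ proves $(*)$. ∎

## 4. A local Morse inequality

Let $(L,h)$ be a Hermitian holomorphic line bundle with Chern form $\theta$ on a Hermitian manifold of dimension $d$. Let $U$ be a relatively compact open set with smooth, possibly empty, boundary.

Consider the Laplacian $\Box=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$ on $L^k$-valued $(0,q)$-forms on $U$, with Dirichlet boundary conditions. Let $N_q(k,\lambda)$ be its number of eigenvalues that are at most $k\lambda$.

**Demailly's spectral theorem** ([D1]; see also [MM, §3.2]). *For $\lambda>0$ outside a countable set, the limit $I_q(\lambda)=\lim_{k\to\infty} d!\,k^{-d}N_q(k,\lambda)$ exists, and*
$$\lim_{\lambda\downarrow0}I_q(\lambda)=(-1)^q\int_{U(\theta,q)}\theta^d .$$

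The next proposition needs no convexity assumption on $U$. The sign of $\psi$ takes its place.

**Proposition 2.** *If $\psi\in C_c^\infty(U)$ and $\psi\ge0$, then $M_U(\theta)\le P_U(\theta+dd^c\psi)$.*

*Proof.* Choose smooth real functions $\chi,\zeta$ such that $\chi^2+\zeta^2=1$, $\chi$ has compact support in $U$, and $\zeta=0$ on $\operatorname{supp}\psi$. Norms are $L^2$ norms on $U$ for the metric $h^k$. Constants $C$ are independent of $k$. Fix $\lambda>0$ and let $k$ be large.

Let $E_0$ be the span of the Dirichlet eigensections with eigenvalue at most $k\lambda$. Its elements are smooth on $\overline U$ and vanish on $\partial U$. Let $E_1$ be the span of the Dirichlet $(0,1)$-eigenforms with eigenvalue at most $8k\lambda$. Put
$$S=\{u\in E_0:\ \chi\bar\partial u\perp E_1\}.$$
Then
$$\dim S\ge N_0(k,\lambda)-N_1(k,8\lambda).\tag{1}$$
Expanding in eigensections gives
$$\|\Box u\|^2\le k\lambda\,\|\bar\partial u\|^2\qquad(u\in E_0).\tag{2}$$

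Let $u\in S$ and $w=\chi\bar\partial u$. The form $w$ has compact support and is orthogonal to $E_1$. Moreover $\bar\partial w=\bar\partial\chi\wedge\bar\partial u$ and $|\bar\partial^*w-\chi\Box u|\le C|\bar\partial u|$. Using (2), we get for large $k$
$$8k\lambda\|w\|^2\le\|\bar\partial w\|^2+\|\bar\partial^*w\|^2\le2\|\Box u\|^2+C\|\bar\partial u\|^2\le4k\lambda\|\bar\partial u\|^2 .$$
Thus $\|\chi\bar\partial u\|^2\le\frac12\|\bar\partial u\|^2$. Since $u$ vanishes on $\partial U$, we may integrate by parts to obtain
$$\begin{aligned}
\tfrac12\|\bar\partial u\|^2\le\|\zeta\bar\partial u\|^2
&=\langle\bar\partial^*(\zeta^2\bar\partial u),u\rangle\\
&\le\big(\|\Box u\|+C\|\bar\partial u\|\big)\|\zeta u\|
\le2\sqrt{k\lambda}\,\|\bar\partial u\|\,\|\zeta u\| .
\end{aligned}$$
Therefore $\|\bar\partial u\|^2\le16k\lambda\|\zeta u\|^2$.

Let $\|\cdot\|_\psi$ and $N_0^\psi$ refer to the metric $he^{-\psi}$, whose Chern form is $\theta+dd^c\psi$. We have $\psi\ge0$ everywhere, and $\psi=0$ wherever $\zeta\ne0$. So for all $u\in S$,
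$$\|\bar\partial u\|_\psi^2\le\|\bar\partial u\|^2\le16k\lambda\|\zeta u\|^2\le16k\lambda\|u\|_\psi^2 .$$
The min–max principle and (1) give
$$N_0(k,\lambda)-N_1(k,8\lambda)\le N_0^\psi(k,16\lambda).$$
Multiply by $d!\,k^{-d}$, let $k\to\infty$, and then let $\lambda\downarrow0$, avoiding the exceptional values. ∎

## 5. Removing a divisor

Call a closed real $(1,1)$-form on a complex manifold $V$ **approximable** if it is a locally uniform limit of forms $\frac1{m_j}c_1(L_j,h_j)$. Here the $m_j$ are positive integers and the $(L_j,h_j)$ are Hermitian holomorphic line bundles on $V$.

Proposition 2 holds for approximable forms and $U\Subset V$. To see this, apply it to $L_j$ and $m_j\psi$, divide by $m_j^d$, and pass to the limit.

**Lemma 3.** *Let $\theta$ be a closed real $(1,1)$-form on $V$ with de Rham class $\sum_{i=1}^N t_i\{\eta_i\}$, where $t_i\in\mathbb R$ and the $\eta_i$ are closed real $2$-forms with integral classes. If each $\eta_i^{0,2}$ is $\bar\partial$-exact, then $\theta$ is approximable.*

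*Proof.* Write $\eta_i^{0,2}=\bar\partial b_i$. Then $\eta_i'=\eta_i-d(b_i+\bar b_i)$ is closed, real and of type $(1,1)$. For rational $r_i\to t_i$, the forms
$$\theta_r=\theta+\sum(r_i-t_i)\eta_i'$$
converge locally uniformly to $\theta$ and have rational classes.

A suitable multiple of $\theta_r$ is therefore the Chern form of a unitary connection on a smooth line bundle. Its curvature has type $(1,1)$, so the $(0,1)$-part of the connection defines a holomorphic structure. ∎

**Proposition 4.** *Let $(Y,\omega)$ be a connected compact Kähler manifold of dimension $d$. Let $s\not\equiv0$ be a holomorphic section of a line bundle $G$, and put $D=\{s=0\}$. If a smooth closed real $(1,1)$-form $\theta$ on $Y$ is approximable on $Y\setminus D$, then*
$$M_Y(\theta)\le P_Y(\theta+dd^cf)\qquad\text{for all }f\in C^\infty(Y,\mathbb R).$$

*Proof.* Give $G$ a Hermitian metric with Chern form $\gamma$. For $0<\delta\le1$ put $F=f+\delta\log|s|^2$. Off $D$ we have $dd^cF=dd^cf-\delta\gamma$.

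Choose a smooth convex function $\ell$ with $\ell(t)=0$ for $t\le-1$ and $\ell(t)=t$ for $t\ge1$. Set $\psi_R=\ell(F+R)$. This function is smooth on $Y$, nonnegative, and zero near $D$. Apply Proposition 2 on smoothly bounded open sets that contain its support and exhaust $Y\setminus D$. We obtain
$$M_Y(\theta)\le P_Y(\theta+dd^c\psi_R).\tag{3}$$

We now estimate the right side. We have
$$dd^c\psi_R=\ell'(F+R)\,(dd^cf-\delta\gamma)+\tau_R,\qquad \tau_R=\ell''(F+R)\,\tfrac{i}{2\pi}\partial F\wedge\bar\partial F .$$
Here $0\le\ell'\le1$, and $\tau_R\ge0$ has rank at most one. By Stokes' formula and dominated convergence,
$$\int_Y\tau_R\wedge\omega^{d-1}=-\int_Y\ell'(F+R)(dd^cf-\delta\gamma)\wedge\omega^{d-1}\ \xrightarrow[R\to\infty]{}\ \delta\int_Y\gamma\wedge\omega^{d-1}.\tag{4}$$

Let $B_R=\{F<1-R\}$. Its volume tends to zero as $R\to\infty$. Outside $B_R$,
$$\theta+dd^c\psi_R=\theta+dd^cf-\delta\gamma.$$
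Everywhere on $Y$ we have $\theta+dd^c\psi_R\le C\omega+\tau_R$, with $C$ independent of $R$ and $\delta$. So wherever $\theta+dd^c\psi_R$ is positive, its top power is at most $C^d\omega^d+d\,C^{d-1}\tau_R\wedge\omega^{d-1}$. Hence (3) gives
$$M_Y(\theta)\le P_Y(\theta+dd^cf-\delta\gamma)+C^d\int_{B_R}\omega^d+d\,C^{d-1}\int_Y\tau_R\wedge\omega^{d-1}.$$
Let $R\to\infty$, using (4), and then let $\delta\to0$. ∎

This already proves Theorem A(a). The complement of a hyperplane section is Stein, so Lemma 3 applies there to every $\theta$.

## 6. Non-projective manifolds

A Kähler manifold may contain no divisors. We therefore look for a suitable divisor on a projective bundle over it, in the spirit of Jouanolou's trick.

Say that a compact Kähler manifold $X$ has **property (K)** if there exist

* a generically finite holomorphic surjection $g:X'\to X$ from a connected compact Kähler manifold, and
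* a holomorphic vector bundle $W$ on $X'$ with a holomorphic section $s\not\equiv0$,

such that the following composition is zero:
$$H^2(X,\mathcal O)\xrightarrow{\ g^*\ }H^2(X',\mathcal O)\xrightarrow{\ s\ }H^2(X',W).$$

**Proposition 5.** *If $X$ has property (K), then (I) holds on $X$.*

*Proof.* Let $\pi:Y=\mathbb P(W)\to X'$ be the bundle of rank-one quotients, with fibre dimension $r$. It is a compact Kähler manifold. Put $p=g\circ\pi$ and $G=\mathcal O_Y(1)$. The surjection $\pi^*W\to G$ sends $s$ to a section $\tilde s\not\equiv0$. Let $D$ be its zero set.

Let $\eta$ be a closed real $2$-form on $X$. By (K), we have $s\cdot g^*\eta^{0,2}=\bar\partial w$ for some $W$-valued $(0,1)$-form $w$. Let $\tilde w$ be the induced $G$-valued form on $Y$. Then
$$p^*\eta^{0,2}=\bar\partial(\tilde w/\tilde s)\quad\text{on }Y\setminus D .$$

Let $\gamma$ be the Chern form of $G$ for a metric induced from $W$. It is positive on the fibres of $\pi$, with fibre volume $1$. Integral classes span $H^2(X,\mathbb R)$, so Lemma 3 shows that $p^*\theta+t\gamma$ is approximable on $Y\setminus D$. For $\theta'=\theta+dd^cf$ and $t>0$, Proposition 4 gives
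$$M_Y(p^*\theta+t\gamma)\le P_Y(p^*\theta'+t\gamma).\tag{5}$$

Split $TY$ into the vertical bundle of $\pi$ and its $\gamma$-orthogonal complement, and write $\gamma=\gamma_V+\gamma_H$ accordingly. The form $p^*\theta+t\gamma$ is block diagonal, with blocks $p^*\theta+t\gamma_H$ and $t\gamma_V>0$. Its index is that of the first block, and its top power is
$$\binom{n+r}{r}t^r\,(p^*\theta+t\gamma_H)^n\wedge\gamma_V^r .$$
By continuity of the Morse integrands and integration along the fibres,
$$\lim_{t\downarrow0}t^{-r}M_Y(p^*\theta+t\gamma)=\binom{n+r}{r}M_{X'}(g^*\theta)=\binom{n+r}{r}\deg(g)\,M_X(\theta).$$
The same formula holds for $P$ and $\theta'$. So (5) implies $(*)$, and Theorem C gives (I). ∎

**Lemma 6.** *Let $X'\to X$ be a generically finite holomorphic surjection from a connected compact Kähler manifold. If $X'$ carries a nonzero holomorphic $q$-form $\sigma$ with $q\ge n-1$, then $X$ has property (K).*

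*Proof.* Let $\omega$ be a Kähler form on $X'$. Wedge product with $\omega$ defines a class in $H^1(X',\mathcal Hom(\Omega^{q-1},\Omega^q))$, and hence an extension of vector bundles
$$0\to\Omega^q\to W\to\Omega^{q-1}\to0 .$$
Up to sign, the connecting map $H^1(X',\Omega^{q-1})\to H^2(X',\Omega^q)$ is the Lefschetz map $H^{q-1,1}\to H^{q,2}$. Its source has total degree $q\ge n-1$, so it is surjective by the hard Lefschetz theorem.

Hence $H^2(X',\Omega^q)\to H^2(X',W)$ is zero. Take $s$ to be the image of $\sigma$ in $H^0(X',W)$. Multiplication by $s$ on $H^2(X',\mathcal O)$ factors through this zero map. ∎

**Proof of Theorem A(a)–(d).** By Proposition 5, it suffices to verify (K).

(a) Take $X'=X$. Let $W$ be a very ample line bundle with $H^2(X,W)=0$, which exists by Serre vanishing.

(b) Choose $0\ne\tau\in H^0(X,K_X^{m})$ with $m\ge1$. Take an irreducible component of $\{\xi\in K_X:\xi^m=\tau\}$ that dominates $X$. It is a compact subvariety of the Kähler manifold $\mathbb P(K_X\oplus\mathcal O)$, so it has a Kähler resolution $X'$.

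The map $g:X'\to X$ is generically finite. The tautological section of $g^*K_X$ gives a nonzero section of $K_{X'}$. Apply Lemma 6 with $q=n$.

(c) If $H^2(X,\mathcal O)=0$, take $X'=X$, $W=\mathcal O$ and $s=1$. Otherwise Hodge symmetry gives a nonzero holomorphic $2$-form. Since $2\ge n-1$, Lemma 6 applies.

(d) Let $h:X\dashrightarrow B$ be the MRC fibration [Ca], with $B$ a compact Kähler manifold. By the previous cases, $B$ has property (K), with data $g_B:B'\to B$, $W$ and $s$. We use the standard fact that holomorphic forms on $X$ are pulled back from $B$, because the general fibre is rationally connected.

In the fibre product over $B$ of the graph of $h$ with $B'$, take a component dominating $X$. It is a subvariety of $X\times B'$, so it has a Kähler resolution $X'$. The map $g:X'\to X$ is generically finite, and $h':X'\to B'$ is surjective. Conjugating holomorphic $2$-forms gives
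$$g^*H^2(X,\mathcal O)=h'^*g_B^*H^2(B,\mathcal O).$$
Therefore $h'^*W$ and $h'^*s$ verify (K) for $X$. ∎
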